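\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\tfrac{\pi}{2}}
\newcommand{\E}{\mathcal{E}}

\title{A proof of Wright's conjecture for feedback\\ with negative Schwarzian derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liz, Pinto, Robledo, Tkachenko and Trofimchuk conjectured that Wright's
stability threshold $\pp$ holds for every equation $x'(t)=-f(x(t-1))$ with
monotone or unimodal feedback of negative Schwarzian derivative. Global
attractivity was known for $f'(0)\le\frac32$, and for $f'(0)\le\frac{37}{24}$
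when $f$ is monotone. We prove the conjecture on the whole range
$0<f'(0)\le\pp$. The method is to enclose the bounded solutions in an explicit
family of closed curves in the phase plane, which shrinks to the origin. All
estimates are done by hand, so we also obtain a proof of Wright's original
conjecture that needs no computer. Furthermore, we disprove the conjectured
extension to $x'(t)=-\delta x(t)-f(x(t-1))$: for every $\delta\ge5$ a stable
equilibrium can coexist with a periodic orbit.
\end{abstract}

\begin{center}
{\bf\small Keywords.} {\small Delay Differential Equation, Wright's Conjecture,
Schwarzian Derivative,\\ Global Stability, Phase Plane Comparison, Subcritical Hopf Bifurcation}
\end{center}

\section{Introduction}

Negative feedback restores an equilibrium when it acts quickly, and creates
oscillations when it acts late. Linearization tells us where small oscillations
begin, but it cannot exclude large ones. The classical test case for this
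problem is Wright's equation
\begin{equation}\label{e:wright}
y'(t)=-\alpha\,y(t-1)[1+y(t)],\qquad y>-1 .
\end{equation}
Wright \cite{W} showed that all solutions tend to zero when
$0<\alpha\le\frac32$, and conjectured that this persists up to the linear
stability threshold $\alpha=\pp$. B\'anhelyi, Csendes, Krisztin and Neumaier
\cite{BCKN} reached $\alpha=1.5706$, and van den Berg and Jaquette \cite{BJ}
completed the proof. Both steps are computer assisted, as is the later proof by
Jaquette \cite{J} that the slowly oscillating periodic orbit is unique for
$\alpha>\pp$.

The substitution $x=-\log(1+y)$ turns \eqref{e:wright} into
\begin{equation}\label{e:main}
x'(t)=-f(x(t-1))
\end{equation}
with $f(x)=\alpha(1-e^{-x})$. Liz, Pinto, Robledo, Tkachenko and Trofimchuk
\cite{LPRTT} proposed that the relevant feature of this nonlinearity is the
sign of its Schwarzian derivative $Sf=f'''/f'-\frac32(f''/f')^2$, which equals
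$-\frac12$. In our sign convention their hypotheses (H) are:
\begin{itemize}
\item[(H1)] $f\in C^3(\R)$, $f'(0)>0$, and $xf(x)>0$ for $x\ne0$.
\item[(H2)] $f$ is bounded above and has at most one critical point, which is a local extremum.
\item[(H3)] $Sf(x)<0$ whenever $f'(x)\neq0$.
\end{itemize}

\begin{conjecture}[Conjecture 1.2 in \cite{LPRTT}]\label{c:one}
If $f$ satisfies \textup{(H)} and $f'(0)\le\pp$, then every solution of
\eqref{e:main} tends to zero.
\end{conjecture}

We have included the endpoint, as in \cite{DHKT}; the original statement has
$f'(0)<\pp$. In \cite{LPRTT} the conjecture was proved for $f'(0)\le\frac32$.
Bal\'azs and R\"ost \cite{BR} showed that (H) forces the Hopf bifurcation at
$f'(0)=\pp$ to be supercritical. The best global result we know of is due to
D\'iaz, Has\'ik, Kopfov\'a and Trofimchuk \cite{DHKT}, who used interval
arithmetic to reach $f'(0)\le\frac{37}{24}$ for monotone $f$. They also
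obtained the full range for monotone $f$ with $f''(0)=0$. Our main result
settles the conjecture.

\begin{theorem}\label{t:main}
If $f$ satisfies \textup{(H)} and $f'(0)\le\pp$, then the zero solution of
\eqref{e:main} is globally asymptotically stable.
\end{theorem}

The constant is optimal, since zero is unstable for $f'(0)>\pp$.
Theorem~\ref{t:main} contains the main theorem of \cite{BJ}, and its proof uses
neither \cite{BCKN} nor \cite{BJ}. It also replaces $\frac32$ by the sharp
constant $\pp$ in the criteria of \cite{LPRTT} for the food-limited and Allee
population models.

The result follows from Lemma~\ref{l:schwarz} combined with the next theorem,
which requires no smoothness and allows any number of extrema.

\begin{theorem}\label{t:general}
Let $f:\R\to\R$ be continuous and bounded above or below, with $xf(x)>0$ for
$x\neq0$. Assume that for some $b\in\R$ the function
\[
\kappa(x):=\frac{(1+bx)f(x)}{x},\qquad x\neq0,\quad 1+bx>0,
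\]
is smaller than $\pp$, and is nonincreasing in $|x|$ on each side of the origin.
Then the zero solution of \eqref{e:main} is globally asymptotically stable.
\end{theorem}

Roughly, we construct periodic functions $X$ whose curves $(X,X')$ cannot be
touched from the inside by the set of bounded solutions. One such curve
encloses this set, and we then shrink the curve to the origin. Two ingredients
come from earlier work. Comparing $f$ with the M\"obius map $x/(1+bx)$ is the
central idea of \cite{LPRTT}. Comparing trajectories of delay equations in a
plane goes back to Kaplan and Yorke \cite{KY}, and our condition on $\kappa$ is
related to the monotonicity of $xf'(x)/f(x)$ that Cao \cite{C} used in this
setting to prove uniqueness of periodic orbits. The new ingredients are the
comparison principle in Proposition~\ref{p:comparison}, which applies to
arbitrary bounded solutions and nonmonotone feedback, and the explicit curves
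in Definition~\ref{d:X}.

Liz, Tkachenko and Trofimchuk \cite{LTT} went on to formulate a broader
conjecture for the equation with friction,
\begin{equation}\label{e:friction}
x'(t)=-\delta x(t)-f(x(t-1)),\qquad \delta\ge0 .
\end{equation}

\begin{conjecture}[Conjecture 2.1 in \cite{LTT}]\label{c:two}
If $f$ satisfies \textup{(H)} and the zero solution of \eqref{e:friction} is
locally asymptotically stable, then it is globally attracting.
\end{conjecture}

The statement in \cite{LTT} even allows $Sf\le0$. We show that it is false in
either form.

\begin{theorem}\label{t:counter}
For every $\delta\ge5$ there is a bounded, increasing, real analytic $f$
satisfying \textup{(H)}, for which the zero solution of \eqref{e:friction} is
exponentially stable and \eqref{e:friction} has a nonconstant periodic solution.
\end{theorem}

The mechanism is a subcritical Hopf bifurcation. This follows the strategy by
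which Jim\'enez L\'opez and Parre\~no \cite{LP} disproved the analogous
conjecture for Clark's difference equation. We do not decide
Conjecture~\ref{c:two} for $0<\delta<5$, nor its special case for Nicholson's
blowflies equation, conjectured by Smith \cite[p.~116]{S}.

Section~\ref{s:prelim} reduces the problem to bounded entire solutions.
Section~\ref{s:comparison} contains the comparison principle and the
construction of the curves. The theorems are proved in Section~\ref{s:global},
with two computations deferred to the appendices.

\section{Preliminaries}\label{s:prelim}

A solution of \eqref{e:main} is determined for all $t\geq 0$ by its continuous
initial data on $[-1,0]$, through the method of steps. A solution defined on
all of $\R$ is called \emph{entire}. Given $b\in\R$ we write
\[
J:=\{x\in\R:1+bx>0\},\qquad r(x)=r_b(x):=\frac{x}{1+bx}.
\]
Thus $r$ is increasing on $J$, and $f=\kappa r$ on $J\setminus\{0\}$.
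We first explain the role of the Schwarzian derivative. The following lemma
refines \cite[Lemma 2.1]{LPRTT}, which gives the bound $\kappa<f'(0)$.

\begin{lemma}\label{l:schwarz}
Let $f$ satisfy \textup{(H)}, and set $\alpha=f'(0)$ and $b=-f''(0)/(2\alpha)$.
Then $\kappa<\alpha$, and $\kappa$ is decreasing in $|x|$ on each side of the origin.
\end{lemma}

\begin{proof}
The function $\beta(x):=\alpha/f(x)-1/x$ extends continuously to $\R$ with
$\beta(0)=b$. We claim that
\[
\beta'(x)=\frac1{x^2}-\frac{\alpha f'(x)}{f(x)^2}>0\qquad\text{for }x\neq0 .
\]
This is clear if $f'(x)\le0$. If $f'(x)>0$, then by (H2) we have $f'>0$ on the
segment from $0$ to $x$. There $g:=(f')^{-1/2}$ satisfies
$g''=-\frac12 g\,Sf>0$, so $g$ lies below its chord. This yields the classical inequality
\[
\frac{f(x)}x=\int_0^1\frac{d\theta}{g(\theta x)^2}
>\int_0^1\frac{d\theta}{[(1-\theta)g(0)+\theta g(x)]^2}
=\frac1{g(0)g(x)}=\sqrt{\alpha f'(x)},
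\]
which proves the claim. Finally,
\[
\frac{\alpha}{\kappa(x)}=1+(\beta(x)-b)\,r(x).
\]
Both $\beta-b$ and $r$ are increasing on $J$ and vanish at $0$. Hence their
product is positive for $x\neq0$ and increases with $|x|$ on each side.
\end{proof}

From here through Section~\ref{s:proof} we assume the hypotheses of
Theorem~\ref{t:general}. They are invariant under the change of variables
$x\mapsto\mu x$ with $\mu\ne0$, which replaces $b$ by $b/\mu$. We may therefore
take $b\in\{0,1\}$. We also allow $b=-1$, in order to use the reflection
$x\mapsto-x$. The next two lemmas are standard.

\begin{lemma}\label{l:reduction}
If zero is the only bounded entire solution of \eqref{e:main}, then it is
globally asymptotically stable.
\end{lemma}

\begin{proof}
We first show that every solution is bounded for $t\ge0$. After a reflection we
may assume $f\le K$, so that $x'\ge-K$. If $t\ge1$ and $x(t)<-K$, then
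$x(t-1)<0$ and hence $x'(t)>0$. It follows that $x(t)\ge\min\{x(1),-K\}$ for
$t\ge1$. Consequently $f(x(t-1))$ is bounded below, and the symmetric argument
bounds $x$ from above.

If $|x(t_n)|\ge\epsilon>0$ with $t_n\to\infty$, then by the Arzel\`a--Ascoli
theorem a subsequence of $x(t_n+\cdot)$ converges to a nonzero bounded entire
solution. Hence all solutions tend to zero.

If zero is unstable, there are $\epsilon>0$ and solutions $x_n$, with initial
data tending to zero, that first reach $|x_n|=\epsilon$ at times $t_n$.
Continuous dependence gives $t_n\to\infty$. A subsequence of $x_n(t_n+\cdot)$
converges on $(-\infty,0]$ to a nonzero bounded solution, whose forward
continuation is bounded as well. This is again a contradiction.
\end{proof}

\begin{lemma}\label{l:zeros}
A bounded entire solution has a zero in every half-line $(-\infty,t]$.
\end{lemma}

\begin{proof}
Otherwise $x$ has constant sign on this half-line and $|x|$ is decreasing there.
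Then $x$ has a limit $L\neq0$ at $-\infty$, and $x'$ tends to $-f(L)\ne0$,
which is impossible.
\end{proof}

We fix an arbitrary $R>0$ and define
\[
\E:=\{x: x\text{ is an entire solution of \eqref{e:main} with }|x|\le R\}.
\]
Our goal is to show that $\E=\{0\}$. The set $\E$ is invariant under time
translation and compact under locally uniform convergence. Therefore
\[
\mathcal P:=\{(x(t),x'(t)):x\in\E,\ t\in\R\}=\{(x(0),-f(x(-1))):x\in\E\}
\]
is a compact subset of the plane. For $b=1$ we need one crude estimate, of the
type used in \cite{W,LPRTT}.

\begin{lemma}\label{l:apriori}
Let $b=1$. Then every $x\in\E$ satisfies $x\le2.7$ and $x'\le2.7$.
\end{lemma}

\begin{proof}
For $\xi>0$ we have $f(\xi)<\pp r(\xi)<\pp$, so all solutions satisfy $x'>-\pp$.
Choose $x\in\E$ such that $x(1)$ is the smallest value taken in $\E$. Then
$x'(1)=0$, hence $x(0)=0$, and $x(-t)\le\pp t$ for $t\ge0$. We obtain
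\[
-x(1)=\int_0^1f(x(-t))\,dt\le\int_0^{\pi/2}\frac{\xi\,d\xi}{1+\xi}
=\pp-\log(1+\pp)<0.63 .
\]
Thus all solutions in $\E$ take values in $J$ and satisfy
$x'\le\pp\cdot\frac{0.63}{0.37}<2.7$. The largest value taken in $\E$ is
likewise attained one time unit after a zero, so it is at most $2.7$.
\end{proof}

\section{Comparison results}\label{s:comparison}

\subsection{A comparison principle}

We compare solutions with periodic functions which, like slowly oscillating
solutions, have an extremum exactly one time unit after each zero.

\begin{definition}\label{d:barrier}
Let $X:\R\to J$ be a $C^1$ function of period $p+\tilde p$, where
$p,\tilde p>1$. Assume that
\[
X(0)=X(p)=0,\qquad X'>0\text{ on }(1-\tilde p,1),\qquad X'<0\text{ on }(1,p+1),
\]
and put $V:=r\circ X$. We call $X$ a \emph{barrier} for $r$ if the following hold.
\begin{itemize}
\item[\textup{(B1)}] $|X'(t+1)|\ge\pp V(t)$ for $0\le t\le p$.
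\item[\textup{(B2)}] If $t,t'\in(0,1]$ and $\pp V(t')>|X'(t+1)|$, then
\[
\frac{X(1)-X(t+1)}{|X'(t+1)|}<\frac1{V(t')}\int_0^{t'}V(\theta)\,d\theta .
\]
\end{itemize}
\end{definition}

The range of $X$ is $[-m,M]$, where $M:=X(1)$ and $m:=-X(p+1)$. For
$\xi\in[-m,M]$ we denote by $U^+(\xi)$ and $U^-(\xi)$ the speeds $|X'|$ with
which $X$ passes the level $\xi$ on its way up and on its way down. These
functions are continuous, positive on $(-m,M)$, and zero at the endpoints.

\begin{definition}
We say that $\E$ is \emph{trapped above} by $X$ if for all $x\in\E$ and $t\in\R$
\[
x(t)\le M,\qquad\text{and}\qquad x'(t)\le U^+(x(t))\quad\text{whenever }x(t)\ge0 .
\]
It is \emph{trapped below} by $X$ if for all $x\in\E$ and $t\in\R$
\[
x(t)\ge -m,\qquad\text{and}\qquad x'(t)\ge -U^-(x(t))\quad\text{whenever }x(t)\le0 .
\]
We add the word \emph{strictly} if the bounds on both $x(t)$ and $x'(t)$ are strict.
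\end{definition}

\begin{proposition}\label{p:comparison}
If $\E$ is trapped above by a barrier $X$, then it is strictly trapped below by $X$.
\end{proposition}

\begin{proof}
Call a level $\xi\in[-m,M)$ \emph{exceptional} if some $x\in\E$ satisfies
$x(0)=\xi$ and $x'(0)\le-U^-(\xi)$. We will show that there are no such levels.
An exceptional level has the form $\xi=X(t+1)$ with $t\in(0,p]$, and then
$y:=x(-1)$ satisfies $y\le M$ and
\begin{equation}\label{e:exceptional}
f(y)\ge|X'(t+1)| .
\end{equation}

We first exclude $t\in(0,1]$. In this case $X'(t+1)\ne0$, so $0<y\le M$ and we
may write $y=X(t')$ with $t'\in(0,1]$. Since $\kappa<\pp$, we have
\begin{equation}\label{e:hypB2}
\pp V(t')>f(y)\ge|X'(t+1)| .
\end{equation}
Let $t_1<-1$ be the last zero of $x$ before $-1$, which exists by
Lemma~\ref{l:zeros}. Let $t_2\in(t_1,-1]$ be the first time after $t_1$ at which
$x=y$. Define $F(\zeta):=\int_0^\zeta r(\eta)/U^+(\eta)\,d\eta$, so that
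$F(y)=\int_0^{t'}V$. On $[t_1,t_2)$ we have $0\le x<y$ and $x'\le U^+(x)$, hence
$(F\circ x)'\le r(x)$. By the monotonicity of $\kappa$ we also have
$f(x)\ge\kappa(y)r(x)$ on this interval. Since $f(x)\ge0$ on $[t_1,-1]$, it
follows that
\[
M-\xi\ \ge\ x(t_1+1)-x(0)=\int_{t_1}^{-1}f(x(\theta))\,d\theta
\ \ge\ \kappa(y)\int_{t_1}^{t_2}r(x(\theta))\,d\theta
\ \ge\ \frac{f(y)}{V(t')}\int_0^{t'}V .
\]
By \eqref{e:hypB2} and (B2), the right hand side is larger than
$X(1)-X(t+1)=M-\xi$. This is a contradiction.

All exceptional levels therefore lie in $[-m,X(2)]$. Suppose that there are any.
As $\mathcal P$ is compact, there is a largest one, $\xi=X(t+1)$, and
$t\in(1,p]$. By \eqref{e:exceptional} and (B1) we have $f(y)\ge\pp r(X(t))\ge0$.
This implies $y\ge0$, and then $y\ge X(t)$, because $f\le\pp r$ on $[0,M]$.
Hence there is an interval $[t_1,t_2]\subset[-1,0]$ with
\[
x(t_1)=X(t),\qquad x(t_2)=\xi,\qquad \xi<x<X(t)\ \text{ on }(t_1,t_2).
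\]
Let $\tau$ be the inverse of $X|_{[1,p+1]}$. No level in $(\xi,X(t))$ is
exceptional, so $(\tau\circ x)'=-x'/U^-(x)<1$ on $(t_1,t_2)$. The mean value
theorem gives
\[
1=\tau(\xi)-\tau(X(t))<t_2-t_1\le1,
\]
which is again a contradiction. Thus no level is exceptional.

It remains to show that $x>-m$ for all $x\in\E$. If $x(t)\le-m$, then $x$ has an
earlier zero by Lemma~\ref{l:zeros}. At the first time after this zero at which
$x=-m$ we have $x'\le0=-U^-(-m)$, so $-m$ would be exceptional.
\end{proof}

\subsection{Constructing explicit barriers}

For $b=0$ the natural barriers are the multiples of $\sin(\pp t)$. For $b\neq0$
we take a M\"obius function of $\sin u$, and let the angle $u$ move by a flow of
M\"obius transformations of the circle. The time delay then acts algebraically.

\begin{definition}\label{d:X}
Let $b\in\{-1,0,1\}$ and $a>0$ be such that $s:=ab$ satisfies $|s|\le\frac12$. Set
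\[
A:=\frac{a(5-s^2)}2,\qquad B:=\frac{s(3-s^2)}2,\qquad
\Omega:=\int_0^{\pi/2}\frac{du}{1+s\cos u-s\sin u}.
\]
Let $u(t)$ be the solution of
\begin{equation}\label{e:u}
u'=\Omega\,(1+s\cos u-s\sin u),\qquad u(0)=0,
\end{equation}
and define
\[
X(t)=X_{a,b}(t):=\frac{A\sin u(t)}{1-B\sin u(t)} .
\]
\end{definition}

We note that $u'>0$ and $|B|\le\frac{11}{16}$, and that $u(1)=\pp$ by the choice
of $\Omega$. Since $bA-B=s$, we have $1+bX=(1+s\sin u)/(1-B\sin u)>0$. Hence $X$
takes values in $J$, and
\begin{equation}\label{e:V}
V=r(X)=\frac{A\sin u}{1+s\sin u},\qquad
X'=\frac{A\Omega\cos u\,(1+s\cos u-s\sin u)}{(1-B\sin u)^2}.
\end{equation}
We define $p$ and $\tilde p$ by $u(p)=\pi$ and $u(p+\tilde p)=2\pi$. The constants
$A$ and $B$ have been chosen so that the factor $\lambda$ in the next lemma has no
term of first order in $s$.

\begin{lemma}\label{l:shift}
We have $u(p+1)=\frac{3\pi}2$. Furthermore, writing $c=\cos u(t)$ and
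$\sigma=\sin u(t)$,
\begin{align}
X(1)-X(t+1)&=\frac{4A}{(1-s^2)^2(2+s)}\cdot\frac{1-c}{2+sc},\label{e:P}\\
X'(t+1)&=-\pp\,\lambda(t)V(t),\label{e:delay}
\end{align}
where
\begin{equation}\label{e:lambda}
\lambda:=\Lambda\,(1-s^2q^2),\qquad
\Lambda:=\frac{2\Omega}{\pi(1-s^2)^2},\qquad
q:=\frac{2\sigma-c}{2+sc}.
\end{equation}
\end{lemma}

\begin{proof}
Define the continuous function $w(u)$ by $e^{iw}=i(e^{iu}+s)/(1+se^{iu})$ and
$w(0)=\pp$. With $N:=1+s^2+2s\cos u$ we have
\[
\sin w=\frac{2s+(1+s^2)\cos u}{N},\qquad
\cos w=-\frac{(1-s^2)\sin u}{N},\qquad
\frac{dw}{du}=\frac{1-s^2}{N}.
\]
Substitution gives the identities
\[
1+s\cos w-s\sin w=\frac{dw}{du}\,(1+s\cos u-s\sin u),\qquad
1-B\sin w=\frac{(1-s^2)^2(2+s\cos u)}{2N}.
\]
By the first one, $w(u(t))$ solves the differential equation in \eqref{e:u}. It
equals $u(1)$ at $t=0$, hence $w(u(t))=u(t+1)$ for all $t$. In particular
$u(p+1)=w(\pi)=\frac{3\pi}2$. The second identity now yields
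\[
X(t+1)=\frac{2A}{(1-s^2)^2}\cdot\frac{2s+(1+s^2)c}{2+sc}.
\]
The derivative of the last fraction with respect to $c$ is $2/(2+sc)^2$. This
gives \eqref{e:P}, as well as
\[
X'(t+1)=-\frac{4A\Omega\,\sigma\,(1+sc-s\sigma)}{(1-s^2)^2(2+sc)^2}.
\]
Equation \eqref{e:delay} follows from \eqref{e:V} and
$4(1+sc-s\sigma)(1+s\sigma)=(2+sc)^2-s^2(2\sigma-c)^2$.
\end{proof}

\begin{proposition}\label{p:barrier}
The function $X_{a,b}$ is a barrier for $r_b$, and
$-X_{a,b}(t+p)=X_{a,-b}(t)$.
\end{proposition}

\begin{proof}
The signs of $X$ and $X'$ are those of $\sin u$ and $\cos u$. Since $u(1)=\pp$ and
$u(p+1)=\frac{3\pi}2$, we have $p,\tilde p>1$, and $X$ has the shape required in
Definition~\ref{d:barrier}. Condition (B1) follows from \eqref{e:delay} and the
bound $\lambda\ge1$ in Lemma~\ref{l:lambda}. Condition (B2) is
Proposition~\ref{p:B2}. For the last assertion, note that $\Omega$ is even in $s$,
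by the substitution $u\mapsto\pp-u$. Hence $u(t+p)-\pi$ solves \eqref{e:u} with
$s$ replaced by $-s$. This replacement preserves $A$ and changes the sign of $B$.
\end{proof}

\begin{corollary}\label{c:strict}
If $\E$ is trapped above by $X_{a,b}$, then it is strictly trapped above and
strictly trapped below by $X_{a,b}$.
\end{corollary}

\begin{proof}
By Proposition~\ref{p:comparison}, $\E$ is strictly trapped below by $X_{a,b}$.
By Proposition~\ref{p:barrier}, this means that $-\E$ is strictly trapped above by
the barrier $X_{a,-b}$. Now $-\E$ is the set of entire solutions bounded by $R$
for the feedback $-f(-x)$, which satisfies our hypotheses with $-b$ in place of
$b$. Applying Proposition~\ref{p:comparison} to this equation and reflecting
back, we find that $\E$ is strictly trapped above by $X_{a,b}$.
\end{proof}

\section{Global results}\label{s:global}

\subsection{A proof of Conjecture~\ref{c:one}}\label{s:proof}

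Let $b\in\{0,1\}$. The admissible values of $a$ form the interval $I=(0,\infty)$
if $b=0$, and $I=(0,\frac12]$ if $b=1$. We write $M_a=A/(1-B)$, $m_a=A/(1+B)$ and
$U_a^+$ for the quantities associated with $X_{a,b}$. For $0\le\xi\le M_a$, the
speed $U^+_a(\xi)$ is given by the second formula in \eqref{e:V}, with
\begin{equation}\label{e:level}
u=\arcsin\frac{\xi}{A+B\xi}.
\end{equation}
In particular it is jointly continuous in $(a,\xi)$.

\begin{lemma}\label{l:start}
There is an $a\in I$ such that $\E$ is trapped above by $X_{a,b}$.
\end{lemma}

\begin{proof}
If $b=0$, then $M_a=\frac52a$ and $U_a^+(\xi)=\pp(M_a^2-\xi^2)^{1/2}$. As
$\mathcal P$ is bounded, any large $a$ will do.

If $b=1$ we take $a=\frac12$, so that $A=\frac{19}{16}$, $B=\frac{11}{16}$ and
$M_a=3.8$. By Lemma~\ref{l:apriori} it suffices to show that $U_a^+(\xi)\ge2.7$
for $0\le\xi\le2.7$. For these levels \eqref{e:level} gives
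$\sigma:=\sin u\in[0,0.9]$. On this interval
$\cos u=\sqrt{1-\sigma^2}\ge1-B\sigma$, since the square root is concave and the
inequality holds at both endpoints. Hence
\[
1+\tfrac12(\cos u-\sigma)\ge\tfrac32-\tfrac{27}{32}\sigma\ge\tfrac32(1-B\sigma).
\]
Using \eqref{e:V} and $\Omega\ge\pp$ (Lemma~\ref{l:lambda}), we conclude that
$U_a^+(\xi)\ge\frac32A\Omega\ge\frac{57\pi}{64}>2.7$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Let $I_0$ be the set of $a\in I$ for which $\E$ is trapped above by $X_{a,b}$.
It is nonempty by Lemma~\ref{l:start}, and closed in $I$ by continuity. If
$a\in I_0$, then by Corollary~\ref{c:strict} the inequalities $\xi<M_a$ and
$v<U_a^+(\xi)$ hold on the compact set $\{(\xi,v)\in\mathcal P:\xi\ge0\}$. They
persist for nearby $a$, so $I_0$ is also open in $I$. Therefore $I_0=I$.

By Corollary~\ref{c:strict}, every $x\in\E$ satisfies $-m_a<x<M_a$ for all
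$a\in I$. Letting $a\to0$ we obtain $\E=\{0\}$. Since $R$ was arbitrary, the
theorem follows from Lemma~\ref{l:reduction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:schwarz}, the hypotheses of Theorem~\ref{t:general} hold with
$b=-f''(0)/(2f'(0))$.
\end{proof}

\subsection{Equations with friction}

We now turn to Conjecture~\ref{c:two}. For $\eta>0$ define
\begin{equation}\label{e:h}
h(x):=\int_0^x\frac{d\xi}{g(\xi)^2},\qquad g(\xi):=1+\xi+\eta\xi^2+\xi^4 .
\end{equation}
Since $g>0$ and $g''>0$ on $\R$, the function $h$ is bounded, increasing and real
analytic, and $Sh=-2g''/g<0$. Thus $f=\alpha h$ satisfies (H) for every
$\alpha>0$. Its Taylor expansion is determined by
\begin{equation}\label{e:taylor}
h(x)=x-x^2+(1-\tfrac23\eta)x^3+O(x^4).
\end{equation}

Fix $\delta>0$, and define $\omega_0\in(\pp,\pi)$, $\alpha_0$ and $\nu$ by
\[
\delta=-\omega_0\cot\omega_0,\qquad \alpha_0:=\frac{\omega_0}{\sin\omega_0},\qquad
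\nu:=\frac{\delta}{\alpha_0}=-\cos\omega_0 .
\]
We recall two classical facts about \eqref{e:friction} with $f=\alpha h$. First,
for $0<\alpha<\alpha_0$ all roots of the characteristic equation
$z+\delta+\alpha e^{-z}=0$ have negative real part, so that zero is exponentially
stable \cite[Appendix]{HL}. Second, at $\alpha=\alpha_0$ the only roots on the
imaginary axis are $\pm i\omega_0$. They are simple and cross transversally, as
$\frac{dz}{d\alpha}=\frac{z+\delta}{\alpha(1+z+\delta)}$ has positive real part
there. The Hopf bifurcation theorem \cite[Section 11.1]{HL} therefore provides a
sequence of nonconstant periodic solutions that tends uniformly to zero, with
parameters $\alpha\to\alpha_0$ and frequencies $\omega\to\omega_0$.

\begin{proof}[Proof of Theorem~\ref{t:counter}]
The quantities $\delta$ and $\nu$ both increase with $\omega_0$. At $\nu=\frac78$
we have $\omega_0<\pi-\frac12$ and $\delta=7\omega_0/\sqrt{15}<5$. Hence
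$\delta\ge5$ implies $\nu>\frac78$. For sufficiently small $\eta>0$, the number
$n$ in \eqref{e:n} then has negative real part and positive imaginary part. By
Proposition~\ref{p:hopf}, all but finitely many of the bifurcating periodic
solutions occur at parameters $\alpha<\alpha_0$, where zero is exponentially
stable. We take $f=\alpha h$ for one such $\alpha$.
\end{proof}

\appendix

\section{Appendix: Bounds for the barriers}

We use the notation of Definition~\ref{d:X} and Lemma~\ref{l:shift}. In
particular $|s|\le\frac12$, $c=\cos u(t)$ and $\sigma=\sin u(t)$.

\begin{lemma}\label{l:lambda}
We have $\Omega\ge\pp$ and $\Lambda\ge(1-s^2)^{-9/4}$. Furthermore,
$1\le\lambda(t)\le\Lambda$ for all $t$.
\end{lemma}

\begin{proof}
Symmetrizing the integral for $\Omega$ under $u\mapsto\pp-u$, we obtain
\[
\Omega=\int_0^{\pi/2}\frac{du}{1-s^2(\cos u-\sin u)^2}
\ge\pp+s^2(\pp-1)\ge\pp\,(1+\tfrac13s^2)\ge\pp\,(1-s^2)^{-1/4}.
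\]
The last step holds because $(1-s^2)^{-1/4}$ is convex in $s^2$, and the
inequality is true at $s^2=0$ and at $s^2=\frac14$, where it reads
$(\frac{13}{12})^4\ge\frac43$. This proves the bounds on $\Omega$ and $\Lambda$.

By the Cauchy--Schwarz inequality,
\[
\pm(2\sigma-c)-1.3\,sc\le\sqrt{4+1.65^2}<2.6 .
\]
Hence $|q|<1.3$ and $q^2<2-s^2$. It follows that $1-s^2q^2\ge(1-s^2)^2$, and
therefore $\lambda\ge1$. The upper bound on $\lambda$ is immediate from
\eqref{e:lambda}.
\end{proof}

To verify (B2) we compare the growth rates of $V(t)$ and $P(t):=X(1)-X(t+1)$ for
$t\in(0,1]$, where $c,\sigma\in[0,1]$. Both functions are positive and increasing
there. From \eqref{e:V} and \eqref{e:P} we compute
\[
\frac{d\log V}{du}=\frac{c}{\sigma(1+s\sigma)},\qquad
\frac{d\log P}{du}=\frac{(2+s)\sigma}{(1-c)(2+sc)},
\]
so that
\begin{equation}\label{e:rho}
\rho(t):=\frac{(\log V)'}{(\log P)'}=\frac{c\,(2+sc)}{(1+c)(2+s)(1+s\sigma)} .
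\end{equation}

\begin{lemma}\label{l:rho}
Let $\gamma(t):=\min\{c^2,\frac14\}$. Then for $t\in(0,1]$
\[
\rho\le\tfrac12+\gamma\qquad\text{and}\qquad |q|\le1-\gamma .
\]
\end{lemma}

\begin{proof}
For fixed $c$ and $\sigma$, both $(2+sc)/(2+s)$ and $1/(1+s\sigma)$ are
nonincreasing in $s$. Setting $s=-\frac12$ in \eqref{e:rho} and using
$\sigma\le1-\frac12c^2$, we find
\[
\rho\le\frac{4c(4-c)}{3(1+c)(2+c^2)} .
\]
The right hand side is smaller than both $\frac34$ and $\frac12+c^2$, because
\begin{align*}
9(1+c)(2+c^2)-16c(4-c)&=c(3c-2)^2+\bigl[37c^2-50c+18\bigr],\\
3(1+c)(2+c^2)(1+2c^2)-8c(4-c)&=6c^4(1+c)+\tfrac35c(5c-2)^2
+\bigl[35c^2-\tfrac{142}5c+6\bigr],
\end{align*}
and the quadratics in brackets have negative discriminant.

If $q\le0$, then $|q|\le c/(2+sc)\le\frac23<1-\gamma$. If $q>0$, then
\[
q\le\frac{2-c^2-c}{2-\frac12c}=(1-c)\,\frac{4+2c}{4-c}\le(1-c)(1+c)\le1-\gamma,
\]
where we have used $4+2c\le4+3c-c^2=(1+c)(4-c)$.
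\end{proof}

\begin{proposition}\label{p:B2}
The function $X_{a,b}$ satisfies \textup{(B2)}.
\end{proposition}

\begin{proof}
Let $t,t'\in(0,1]$ be as in (B2). By \eqref{e:delay} the assumption reads
$V(t')>\lambda(t)V(t)$, and since $\lambda\ge1$ this implies $t'>t$. As
$P(0)=0$ and $P'=\pp\lambda V\le\pp\Lambda V$, we have
$P(t')\le\pp\Lambda\int_0^{t'}V$. It therefore suffices to prove that
\begin{equation}\label{e:goal}
\frac{P(t')}{P(t)}\cdot\frac{V(t)}{V(t')}>\frac{\Lambda}{\lambda(t)} .
\end{equation}
Write $\gamma_0=\gamma(t)$, $q_0=q(t)$ and $\rho_0=\frac12+\gamma_0<1$. The function
$\gamma$ is nonincreasing on $(0,1]$, so Lemma~\ref{l:rho} gives $\rho\le\rho_0$
on $[t,t']$. Integrating \eqref{e:rho}, we obtain
$P(t')/P(t)\ge(V(t')/V(t))^{1/\rho_0}$. Hence
\[
\frac{P(t')}{P(t)}\cdot\frac{V(t)}{V(t')}
\ge\Bigl(\frac{V(t')}{V(t)}\Bigr)^{1/\rho_0-1}>\lambda(t)^{1/\rho_0-1},
\]
and \eqref{e:goal} will follow once we show that $\lambda(t)\ge\Lambda^{\rho_0}$.

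Since $0\le\gamma_0\le\frac14$, we have $\gamma_0^2+\frac14\gamma_0\le\frac18$.
This is equivalent to $(1-\gamma_0)^2\le\frac94(1-\rho_0)$. By Lemma~\ref{l:rho} we
thus have $q_0^2\le1$ and $q_0^2\le\frac94(1-\rho_0)$. Bernoulli's inequality and
Lemma~\ref{l:lambda} now give
\[
\frac{\lambda(t)}{\Lambda}=1-s^2q_0^2\ge(1-s^2)^{q_0^2}
\ge(1-s^2)^{\frac94(1-\rho_0)}\ge\Lambda^{\rho_0-1},
\]
as required.
\end{proof}

\section{Appendix: The direction of the Hopf bifurcation}

We consider \eqref{e:friction} with $f=\alpha h$, where $h$ is given by
\eqref{e:h}, and define
\begin{equation}\label{e:n}
n:=2\eta+\frac{(1-\nu)(7-8\nu+4i\sin\omega_0)}{(1+\nu)(5-4\nu)} .
\end{equation}

\begin{proposition}\label{p:hopf}
Consider a sequence of nonconstant periodic solutions
$x(t)=\sum_k x_ke^{ik\omega t}$ that tends uniformly to zero, with
$(\omega,\alpha)\to(\omega_0,\alpha_0)$. Then $\epsilon:=|x_1|$ is eventually
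positive, and
\[
\frac{\alpha-\alpha_0}{\alpha_0}
=\Bigl(\operatorname{Re}n-\frac{\omega_0}{\alpha_0^2+\delta}\operatorname{Im}n\Bigr)\epsilon^2
+o(\epsilon^2).
\]
\end{proposition}

\begin{proof}
After a time translation we have $x_{\pm1}=\epsilon$. In Fourier space the
equation reads
\begin{equation}\label{e:fourier}
\Gamma(k\omega,\alpha)\,x_k=[h(x)]_k,\qquad\text{where}\quad
\Gamma(\theta,\alpha):=-\frac{(\delta+i\theta)e^{i\theta}}{\alpha}.
\end{equation}
We use the Banach algebra norm $\|x\|=\sum_k|x_k|$. It tends to zero along the
sequence, because the delay equation shows that $x\to0$ in $C^1$. Since $h$ is
analytic, \eqref{e:taylor} holds in this norm.

We have $\Gamma(\omega_0,\alpha_0)=1$ and $\Gamma(0,\alpha_0)=-\nu$, while
$|\Gamma(k\omega,\alpha)|\ge|\delta+2i\omega|/\alpha$ for $|k|\ge2$. The last bound
tends to a limit larger than $1$. Hence $|\Gamma(k\omega,\alpha)-1|$ is bounded
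away from zero for $k\ne\pm1$, and \eqref{e:fourier} gives
$\sum_{k\ne\pm1}|x_k|=O(\|x\|^2)$. It follows that $\epsilon>0$, that
$\|x\|=O(\epsilon)$, and that this sum is $O(\epsilon^2)$.

The equations for $k=0$ and $k=2$ now yield
\[
x_0=\frac{2\epsilon^2}{1+\nu}+o(\epsilon^2),\qquad
x_2=\frac{\epsilon^2}{1-\Gamma(2\omega_0,\alpha_0)}+o(\epsilon^2).
\]
From $\Gamma(2\omega_0,\alpha_0)=-(\nu+2i\sin\omega_0)(-\nu+i\sin\omega_0)^2$ we compute
\[
1-\Gamma(2\omega_0,\alpha_0)=(1+\nu)\bigl[1+2\nu(1-\nu)-2i(1-\nu)\sin\omega_0\bigr],
\]
and the expression in brackets has squared modulus $5-4\nu$. The equation for
$k=1$, divided by $\epsilon$, is
\[
\Gamma(\omega,\alpha)=1-2(x_0+x_2)+(3-2\eta)\epsilon^2+O(\epsilon^3).
\]
Since
\[
\frac{4}{1+\nu}+\frac{2+4\nu(1-\nu)+4i(1-\nu)\sin\omega_0}{(1+\nu)(5-4\nu)}-3+2\eta=n,
\]
this becomes $\Gamma(\omega,\alpha)=1-n\epsilon^2+o(\epsilon^2)$.

The derivative of $\Gamma$ at $(\omega_0,\alpha_0)$ is the real linear map
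\[
(\Delta_\omega,\Delta_\alpha)\mapsto
\frac{\omega_0+i(\alpha_0^2+\delta)}{\alpha_0^2}\,\Delta_\omega-\frac{\Delta_\alpha}{\alpha_0},
\]
which is invertible. Taking imaginary parts gives
$\omega-\omega_0=-\alpha_0^2(\alpha_0^2+\delta)^{-1}\epsilon^2\operatorname{Im}n+o(\epsilon^2)$,
and taking real parts completes the proof.
\end{proof}

\end{document}
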